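# Integral K-theoretic mirror symmetry for Calabi–Yau complete intersections in toric varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Batyrev–Borisov mirror Calabi–Yau $n$-folds satisfy $K^i(Y)\cong K^{i+n}(Y')$ over $\mathbb Z$, torsion included, in every dimension and codimension. The isomorphism exchanges tensor product by toric line bundles with monodromy at the large complex structure limit, in both directions, and it preserves the Euler form up to sign. It comes from a T-duality theorem for all convex Clarke pairs of Landau–Ginzburg orbifolds, which also covers Berglund–Hübsch–Krawitz mirrors.

## 1. Introduction

### 1.1. The problem and earlier results

Doran and Morgan [DM1] computed the integral homology of toric Calabi–Yau threefolds in order to test the integral form of mirror symmetry. Following Kontsevich, this predicts that $K^0$ of a threefold is $K^1$ of its mirror, with tensor product by line bundles corresponding to monodromy [DM2]. The best previous results known to me are these.

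* Batyrev and Borisov [BB2] proved the duality of stringy Hodge numbers. Harder and Lee [HL] extended it to stacky Clarke pairs. These results determine ranks only.
* Batyrev and Kreuzer [BK] matched the torsion for threefold *hypersurfaces* by running through all 473,800,776 reflexive 4-polytopes. Treumann [Tr] records the K-theoretic isomorphism as an open problem and proves it for one pair of flat threefolds.
* Gross [Gr] constructed dual topological torus fibrations for the quintic and its mirror. Matessi and Renaudineau [MRe] proved integral mirror symmetry for *tropical* homology of hypersurfaces with unimodular triangulations.
* Iritani [Ir] matched periods and integral structures for K-classes restricted from the ambient toric orbifold, and for the class of a point. This misses torsion and, in general, the non-ambient classes. Lee's recent work on periods [Le] uses complex coefficients.
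* Homological mirror symmetry is known for many Batyrev hypersurfaces [GHHPS]. To deduce the integral statement from it, one would need a conjectural description of the K-theory of Fukaya categories [Tr, §3].

### 1.2. The main theorem

Write $e(t)=\exp(2\pi it)$, $\mathbb T=\mathbb R/\mathbb Z$, and $T_N=N_{\mathbb R}/N$ for a lattice $N$.

Let $N_0,M_0$ be dual lattices of rank $n+r$. Let $\nabla_1,\dots,\nabla_r\subset N_{0,\mathbb R}$ and $\Delta_1,\dots,\Delta_r\subset M_{0,\mathbb R}$ be dual nef-partitions [BB1]. Choose any projective lattice triangulations of the boundaries of the reflexive polytopes $\nabla=\operatorname{conv}\bigcup\nabla_i$ and $\Delta=\operatorname{conv}\bigcup\Delta_i$. They define toric orbifolds $P$ and $P'$. Put
$$A=\{(v,e_i): v\in\nabla_i\text{ is }0\text{ or a vertex of the triangulation}\}\subset N_0\oplus\mathbb Z^r,$$
and define $B\subset M_0\oplus \mathbb Z^r$ in the same way. Let $E_i=\sum_{v\in\nabla_i}D_v$, the sum being over vertices of the triangulation. For $a=(v,e_i)$, let $L_a=\mathcal O_P(D_v)$ if $v\ne0$, and $L_a=\mathcal O_P(-E_i)$ if $v=0$.

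The Calabi–Yau $Y\subset P$ is the common zero locus of the sections
$$f_j=\sum_{b=(m,e_j)\in B}c_b\,z^m\in H^0(P,\mathcal O(E_j)),\qquad c_b=e^{-R\nu(m)}e(\phi_b).$$
Here $\nu$ is a strictly convex support function for the fan of $P'$, and $R\gg0$. We will see that $Y$ is a smooth orbifold for all phases $\phi$. By Ehresmann's theorem it is diffeomorphic to the general member of the family.

Let $K^*(Y)$ be the topological K-theory of orbifold vector bundles. It is ordinary K-theory when $Y$ is a manifold, as happens for maximal triangulations when $n\le3$. Increasing $\phi_b$ by $1$ gives a monodromy automorphism $\mathrm{mon}_b$ of $K^*(Y)$. The Euler form on $K^0(Y)$, and on $K^1(Y)$, is the Dolbeault index $\chi(\alpha,\beta)=\operatorname{ind}_Y(\bar\alpha\beta)$. Define $Y'\subset P'$, $L'_b$ and $\mathrm{mon}'_a$ symmetrically.

**Theorem A.** *There are isomorphisms $\Phi:K^i(Y)\to K^{i+n}(Y')$, $i\in\mathbb Z/2$, such that:*

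1. *$\Phi(L_a\otimes\alpha)=\mathrm{mon}'_a\Phi(\alpha)$ for all $a\in A$, and $\Phi(\mathrm{mon}_b\,\alpha)=L'_b\otimes\Phi(\alpha)$ for all $b\in B$;*
2. *for each $i$ there is a sign $\epsilon_i$ with $\chi(\Phi\alpha,\Phi\beta)=\epsilon_i\,\chi(\alpha,\beta)$ for all $\alpha,\beta\in K^i(Y)$.*

**Corollary 1.** *Smooth Batyrev–Borisov mirror threefolds satisfy $K^0(Y)\cong K^1(Y')$ and $K^1(Y)\cong K^0(Y')$. Suppose both are connected with $b_1=0$. Then*
$$\big(K^0(Y)/\mathrm{tors},\ \chi,\ \otimes L_a\big)\cong\big(H^3(Y',\mathbb Z)/\mathrm{tors},\ \pm\cup,\ \mathrm{mon}'_a\big),$$
*and $|H_1(Y,\mathbb Z)|\cdot|\operatorname{Tors}H^3(Y,\mathbb Z)|=|H_1(Y',\mathbb Z)|\cdot|\operatorname{Tors}H^3(Y',\mathbb Z)|$.*

### 1.3. Landau–Ginzburg orbifolds

Let $N,M$ be dual lattices of rank $d$. Let $\Sigma$ be a simplicial fan in $N_{\mathbb R}$ with a nonzero lattice vector $n_a$ chosen on each ray, $a\in A$. We identify its cones with subsets $\sigma\subset A$. Call $\Sigma$ *convex* if

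* the union of the simplices $\operatorname{conv}(0,n_a:a\in\sigma)$ is convex, and
* some convex function on $|\Sigma|$ has the maximal cones as its domains of linearity.

A *convex Clarke pair* [Cl, HL] consists of convex fans $(\Sigma,n_a)_{a\in A}$ in $N_{\mathbb R}$ and $(\Sigma',m_b)_{b\in B}$ in $M_{\mathbb R}$ with all $\langle m_b,n_a\rangle\ge0$.

The toric orbifold of $\Sigma$ is $X=[\tilde X/(\mathbb C^*)^A]$, where
$$\tilde X=\{(x,z)\in\mathbb C^A\times (N\otimes\mathbb C^*):\{a:x_a=0\}\in\Sigma\},\qquad \lambda(x,z)=\Big(\lambda x,\ z\prod_a\lambda_a^{-n_a}\Big).$$
Let $\nu$ be a function on $|\Sigma'|$ as in the second condition. For $R\gg0$ put
$$w_b=e^{-R\nu(m_b)}e(\phi_b)\,z^{m_b}\prod_a x_a^{\langle m_b,n_a\rangle},\qquad W=\sum_b w_b .$$
Let $G=\mathbb T^A\subset(\mathbb C^*)^A$. For $\Omega\subset X$, the group $K^*(X,\Omega)$ is the $G$-equivariant K-theory of the corresponding pair in $\tilde X$. Set
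$$K^*(X,W)=K^*(X,\{\operatorname{Re}W\ge1\}),\qquad L_a=\mathcal O_X(D_a).$$
Define $(X',W')$ symmetrically.

**Theorem B.** *For every convex Clarke pair, the groups $K^*(X,W)$ form a local system over the torus of phases. There are isomorphisms $\Phi:K^i(X,W)\to K^{i+d}(X',W')$ satisfying (1) of Theorem A.*

**Corollary 2.** *Let $f=\sum_{b=1}^d\prod_{a=1}^d x_a^{k_{ab}}$ with $k_{ab}\in\mathbb Z_{\ge0}$ and $\det (k_{ab})\neq0$. Let $\Gamma$ be any group of diagonal symmetries of $f$, and let $(f^T,\Gamma^T)$ be the Berglund–Hübsch–Krawitz dual. Then*
$$K^i_\Gamma(\mathbb C^d,f^{-1}(1))\cong K^{i+d}_{\Gamma^T}(\mathbb C^d,(f^T)^{-1}(1)).$$

For $\Gamma=1$ and $f$ of type ADE, such an isomorphism was found case by case by Milanov and Zha [MZ], who also match periods. This paper makes no claims about periods or conifold monodromy.

### 1.4. Method and tools

We replace $(X,W)$ and $(X',W')$ by torus fibrations over one finite complex $Q$. Where a circle collapses on one side, a subtorus is deleted on the other. Both operations amount to taking invariants of a circle action on an algebra of compact operators. T-duality then becomes a crossed product, even at singular fibres.

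The complex underlying $Q$ appears in [BM, HL]. Sections 2 and 3 are in the spirit of tropical localization [Mi] and skeleta [RSTZ]. T-duality by crossed products comes from [MRo], and Treumann [Tr] proposed approaching this problem by T-duality.

We use the following standard facts.

* Closed invariant semialgebraic subsets are equivariant neighbourhood deformation retracts, so Mayer–Vietoris applies to finite unions of them.
* The Dolbeault index of orbifolds is compatible with K-theoretic pushforward along embeddings. On holomorphic bundles it is the Euler characteristic [Ka].
* The Green–Julg theorem, invariance of K-theory under full corners, Green's imprimitivity theorem, and Takai duality [Bl, Wi].
* The Connes–Thom isomorphism $K_i(D)\cong K_{i+d}(D\rtimes\mathbb R^d)$ [Co, ENN]. It is natural in $D$ and is the Bott map for the trivial action. Up to sign, it commutes with external products, complex conjugation and iterated crossed products. Up to sign, its composite with the Connes–Thom map of the dual action is the Takai isomorphism.

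## 2. A flow

Fix a convex Clarke pair. Put
$$\|w\|=\max_b|w_b|,\qquad\rho=\max(1,\|w\|),\qquad\delta=\frac1{4|B|+4}.$$

**Lemma 1.** (a) *Given $\varepsilon>0$, if $R$ is large then $\{b:|w_b|>\varepsilon\rho\}\in\Sigma'$ at every point of $X$.*

(b) *For each $\tau\in\Sigma'$, some point of the open torus has $\rho=1$ and $|w_b|=1$ for all $b\in\tau$.*

*Proof.* Suppose $I\subset B$ is not in $\Sigma'$. By convexity, $|I|^{-1}\sum_I m_b=\sum_{b\in\tau}\lambda_bm_b$ with $\tau\in\Sigma'$, $\lambda_b\ge0$ and $\sum\lambda_b\le1$. Strict convexity gives
$$\kappa_I=|I|^{-1}\sum_I\nu(m_b)-\sum_\tau\lambda_b\nu(m_b)>0.$$
On the open torus,
$$\prod_I|w_b|^{1/|I|}=e^{-R\kappa_I}\prod_\tau|w_b|^{\lambda_b}\le e^{-R\kappa_I}\rho.$$
The inequality extends to $X$ by continuity, which proves (a). For (b), take as logarithmic moduli a linear function that is at most $R\nu$ and equals $R\nu$ on $\tau$. ∎

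For $0\le\eta\le\frac14$ define closed sets
$$H_\eta=\{\operatorname{Re}W+\eta\rho\ge1\},\qquad \Omega_b=\{\operatorname{Re}w_b+\tfrac12|w_b|\ge\delta\rho\},\qquad\Omega=\bigcup_b\Omega_b .$$
Let $\psi$ be the continuous function equal to $0$ on $[0,\delta/4]$, equal to $1$ on $[\delta/2,1]$, and linear in between. Put $q_b=\psi(|w_b|/\rho)$. On $\Omega_b$ we have $|w_b|\ge2\delta\rho/3$, so $q_b=1$ near $\Omega_b$.

**Lemma 2.** *For $R\gg0$ there is an open set $\mathcal U\subset X$ containing $\Omega$ and all $H_\eta$, such that each of these inclusions is a weak $G$-equivalence in $\tilde X$. In particular $K^*(X,W)\cong K^*(X,\Omega)$.*

*Proof.* For $\tau\in\Sigma'$ choose vectors $n_b^\tau\in N_{\mathbb R}$, $b\in\tau$, dual to the $m_b$, $b\in\tau$. Put
$$v_\tau=\sum_{b\in\tau}\frac{\rho q_b}{w_b}\,n^\tau_b:X\to N\otimes\mathbb C .$$
These functions are locally Lipschitz and bounded independently of $R$.

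Let $\varepsilon<\delta/8$ and take $R$ as in Lemma 1. The open sets $\{|w_b|<2\varepsilon\rho\text{ for all }b\notin\tau\}$ cover $X$. Let $v$ be the average of the $v_\tau$ under a subordinate locally Lipschitz partition of unity. Since $v$ is bounded, the equations $\dot x=0$, $\dot z=zv$ define a complete equivariant flow on $\tilde X$.

Along the flow, $\dot w_b=\langle m_b,v\rangle w_b$. If $\varepsilon$ was chosen small enough, then
$$\dot w_b=\rho q_b\ \text{ when }|w_b|\ge2\varepsilon\rho,\qquad |\dot w_b|\le\delta\rho\ \text{ otherwise}.$$
Hence $|\dot\rho|\le\rho$ almost everywhere on each orbit, and
$$\operatorname{Re}\dot W\ge\tfrac34\rho\quad\text{wherever }\|w\|\ge\delta/2. \tag{2.1}$$

We have $\|w\|>\delta/2$ on $H_\eta$ and on $\Omega$. Near $H_\eta$, the function $\operatorname{Re}W+\eta\rho$ increases at rate at least $\rho/2$. Near $\Omega_b$, the function $\operatorname{Re}w_b+\frac12|w_b|-\delta\rho$ increases at rate at least $(\frac12-\delta)\rho$. So $H_\eta$ and $\Omega$ are forward invariant.

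On both sets, $\operatorname{Re}W-\rho/4$ increases at rate at least $\frac12$. Every orbit starting in either set therefore enters the open set $\{\operatorname{Re}W-\rho/4>1\}$, which is forward invariant and lies in $H_0\cap\Omega$.

Let $\mathcal U$ consist of all points whose forward orbit enters this open set. The flow preserves $H_\eta$ and $\Omega$, and carries any compact subset of $\mathcal U$ into both in finite time. This proves the lemma. ∎

## 3. A finite model

Let $C=A\sqcup B$, and let $S$ be the simplicial complex
$$S=\{\sigma\sqcup\tau:\ \sigma\in\Sigma,\ \tau\in\Sigma',\ \langle m_b,n_a\rangle=0\text{ for }a\in\sigma,\ b\in\tau\}.$$
Put
$$Q=\{q\in[0,1]^C:\operatorname{supp}q\in S\},\qquad Q_c=\{q_c=1\},\qquad Q^\circ=Q\setminus\bigcup_cQ_c .$$
**These spaces are the same for $(X,W)$ and $(X',W')$.** Define
$$Z=(Q\times\mathbb T^A\times T_N)/\!\sim,\qquad (q,t,u)\sim(q,t+se_a,u+sn_a)\ \text{ for }q\in Q_a,\ s\in\mathbb R.$$
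The group $G$ acts by translating $t$. Let $F=\bigcup_bF_b$, where
$$F_b=\{q\in Q_b,\ \cos2\pi(\phi_b+\langle m_b,u\rangle)\ge-\tfrac12\}\subset Z.$$

Let $X_+=X/T_N$ be the nonnegative part of $X$. Its closed subsets $\{x_a=0\}$ and $\{|w_b|\ge\delta\rho/4\}$ have nerve contained in $S$. This follows from Lemma 1 and the fact that $w_b$ vanishes on $\{x_a=0\}$ when $\langle m_b,n_a\rangle>0$.

A finite family of closed sets in a metrizable space has open neighbourhoods with the same nerve. So we can choose continuous $q_a:X_+\to[0,1]$, equal to $1$ exactly on $\{x_a=0\}$, such that $q=(q_a,q_b)$ maps $X_+$ to $Q$. The formulas
$$t=\frac{\arg x}{2\pi},\qquad u=\frac{\arg z}{2\pi}+\sum_a t_an_a$$
lift $q$ to a continuous $G$-map $g:\tilde X\to Z$. It sends $\Omega_b$ into $F_b$.

**Lemma 3.** (a) *The map $g^*:K_G^*(Z,F)\to K^*(X,\Omega)$ is an isomorphism.*

(b) *The map $q^*:K^*(Q,\bigcup Q_c)\to K^*(X_+,\bigcup q^{-1}Q_c)$ is an isomorphism.*

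*Proof.* (a) By Mayer–Vietoris, it suffices to show that
$$\Omega_\tau=\bigcap_{b\in\tau}\Omega_b\longrightarrow F_\tau=\bigcap_{b\in\tau}F_b$$
is a weak $G$-equivalence for all $\tau\subset B$. This includes $\tau=\emptyset$, where the map is $\tilde X\to Z$. Both sides are empty unless $\tau\in\Sigma'$.

For $\sigma\sqcup\tau\in S$, consider the open subsets of the two sides on which $q_a<1$ for all $a\notin\sigma$. These form covers closed under intersection, so we may treat one $\sigma$ at a time. Both open subsets map, compatibly with $g$, to
$$\Theta=\{(t,u)\in(\mathbb T^A\times T_N)/\mathbb T^\sigma:\ \cos2\pi(\phi_b+\langle m_b,u\rangle)\ge-\tfrac12\text{ for }b\in\tau\}.$$
We show that both maps are $G$-equivalences.

In $Z$, first shrink the coordinates of $q$ outside $\sigma\sqcup\tau$ to $0$, then raise those in $\sigma$ to $1$. This is a deformation retraction onto $\Theta$.

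In $\tilde X$, scale the $x_a$ with $a\in\sigma$ to $0$. This fixes $w_b$ for $b\in\tau$ and does not increase $\rho$, so it preserves $\Omega_\tau$. Next translate $u$ so as to contract the phases of the $w_b$, $b\in\tau$, to $0$. This is possible because these $m_b$ are independent.

What remains is a product of two factors. One is the subset of $\Theta$ where these phases vanish, which is a deformation retract of $\Theta$. The other is the set of logarithmic moduli satisfying $|w_b|\ge2\delta\rho/3$ for $b\in\tau$. This set is convex, since $\log|w_b|$ is affine and $\log\rho$ is convex. It is nonempty by Lemma 1(b) and the scaling just used. This proves (a).

(b) For $s\notin S$, both $\bigcap_{c\in s}Q_c$ and its preimage are empty. For $s=\sigma\sqcup\tau\in S$, the first is contractible. The second is $\{x_a=0\ (a\in\sigma),\ |w_b|\ge\delta\rho/2\ (b\in\tau)\}$. Cover it as above, using the $\sigma'\supset\sigma$ with $\sigma'\sqcup\tau\in S$. This cover is closed under intersection, and each member retracts onto a nonempty convex set. So the preimage is contractible too, and Mayer–Vietoris applies. ∎

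## 4. T-duality

### 4.1. Data and their K-groups

In this section $Q$ may be any finite cell complex with subcomplexes $Q_c$, $c\in C$. Let $S$ be their nerve, and put $s(q)=\{c:q\in Q_c\}$. Fix continuous $q_c:Q\to[0,1]$, equal to $1$ exactly on $Q_c$, with $\{c:q_c>0\}\in S$ everywhere.

A *datum* $\mathfrak d$ consists of a lattice $N$, disjoint subsets $A,B\subset C$, and vectors $n_a\in N$, $m_b\in M$. On each simplex of $S$ we require that the $n_a$ are independent, the $m_b$ are independent, and $\langle m_b,n_a\rangle=0$. The dual datum $\mathfrak d^\vee$ exchanges $(N,A,n_a)$ with $(M,B,m_b)$.

A *module* for $\mathfrak d$ is a separable continuous field $\mathcal H$ of nonzero Hilbert spaces on $T_N$. It carries strongly continuous unitary groups $U(v)$, $v\in N_{\mathbb R}$, and $V_c(s)$, $s\in\mathbb R$, and unitaries $\Lambda_c$, for $c\in A\sqcup B$. These satisfy:

* $U(v)$ maps $\mathcal H_{u+v}$ to $\mathcal H_u$, and $V_a(s)$ maps $\mathcal H_{u+sn_a}$ to $\mathcal H_u$. The $V_b(s)$ and $\Lambda_c$ preserve fibres.
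* $V_a(1)=1$, and $V_b(1)=e(\langle m_b,u\rangle)$ on $\mathcal H_u$.
* $U(v)V_b(s)=e(s\langle m_b,v\rangle)V_b(s)U(v)$ and $V_c(s)\Lambda_c=e(s)\Lambda_cV_c(s)$.
* All other pairs commute, except that $V_c$ and $V_{c'}$ need not commute if $\{c,c'\}\notin S$.

The *standard module* is the trivial field with fibre $L^2([0,1]^{A\sqcup B})$. On its sections $\xi(u,t)$, put
$$V_a(s)\xi=\xi(u+sn_a,t+se_a),\qquad V_b(s)\xi=\xi(u,t+se_b),$$
$$U(v)\xi=e\Big(-\sum_b\langle m_b,v\rangle t_b\Big)\xi(u+v,t),\qquad\Lambda_c\xi=e(t_c)\xi .$$
Here $t$ lies in the unit cube. On the right, $\xi$ is extended periodically in $t_a$, and by $\xi(u,t+e_b)=e(\langle m_b,u\rangle)\xi(u,t)$ in $t_b$.

Let $\mathcal K(\mathcal H)$ be the $C^*$-algebra of continuous fields of compact operators. Since $V_c(1)$ is scalar on each fibre, $\operatorname{Ad}V_c$ is a circle action on $\mathcal K(\mathcal H)$. For $s\in S$, write $\mathcal K(\mathcal H)^s$ for the subalgebra fixed by the circles with $c\in s$. Define
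$$\mathcal A(\mathcal H)=\{k\in C(Q,\mathcal K(\mathcal H)):\ k(q)\in\mathcal K(\mathcal H)^{s(q)}\text{ for all }q\}.$$
The $Q_c$ are closed, so partitions of unity give
$$\mathcal A(\mathcal H)=\overline{\operatorname{span}}\{hk:\ s\in S,\ k\in\mathcal K(\mathcal H)^s,\ h\in C(Q),\ s(q)\subset s\text{ on }\operatorname{supp}h\}. \tag{4.1}$$
For the same reason, restriction to a subcomplex of $Q$ is surjective.

**Lemma 4.** *For modules $\mathcal H_1,\mathcal H_2$, the corner $\mathcal A(\mathcal H_1)\subset\mathcal A(\mathcal H_1\oplus\mathcal H_2)$ is full.*

*Proof.* Fix $s\in S$. The algebra $\mathcal K(\mathcal H_1\oplus\mathcal H_2)$ is the closed span of products $k^*k'$, where $k,k':\mathcal H_1\oplus\mathcal H_2\to\mathcal H_1$ are compact and are weight vectors for the circles in $s$. By averaging, the fixed algebra is spanned by the products in which $k$ and $k'$ have equal weight. Multiplying both on the left by a monomial in the $\Lambda_c$ makes them invariant and leaves $k^*k'$ unchanged. Now use (4.1). ∎

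Corner inclusions therefore identify the groups $K_*(\mathcal A(\mathcal H))$ for all modules. We call this group $K(\mathfrak d)$. The automorphisms $\operatorname{Ad}\Lambda_c$ induce automorphisms $\lambda_c$ of $K(\mathfrak d)$.

### 4.2. The duality

**Proposition 5.** *There is a canonical isomorphism $\Phi:K(\mathfrak d)\to K(\mathfrak d^\vee)$ of degree $d=\operatorname{rank}N$ that commutes with all $\lambda_c$. Applying it twice gives $\pm1$ in each degree.*

*Proof.* Given $\mathcal H$, let $\mathcal H^\vee$ be the following field on $T_M$. Its fibre at $\mu$ consists of the locally $L^2$ sections $\zeta(y)\in\mathcal H_y$, $y\in N_{\mathbb R}$, with
$$\zeta(y+n)=e(\langle\mu,n\rangle)\zeta(y)\qquad(n\in N).$$
The operators $U,V_c,\Lambda_c$ act on sections over $N_{\mathbb R}$. Put
$$V_a^\vee(s)=V_a(s),\quad V_b^\vee(s)=e(-s\langle m_b,y\rangle)V_b(s),\quad U^\vee(\mu)=e(-\langle\mu,y\rangle),\quad\Lambda_c^\vee=\Lambda_c .$$

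The operator $V_a^\vee(s)$ preserves fibres, and $V_a^\vee(1)$ is translation by $n_a$, which is $e(\langle\mu,n_a\rangle)$. The operator $V_b^\vee(s)$ maps the fibre at $\mu+sm_b$ to the fibre at $\mu$, and $V_b^\vee(1)=1$. The commutation relations follow from those of $\mathcal H$. For $V_a^\vee$ and $V_b^\vee$ one uses that $\langle m_b,n_a\rangle=0$ when $\{a,b\}\in S$. Thus $\mathcal H^\vee$ is a module for $\mathfrak d^\vee$.

The algebra $\mathcal K(\mathcal H)$ and the group $U$ act on each fibre of $\mathcal H^\vee$. By Green's imprimitivity theorem for $N\subset N_{\mathbb R}$, these actions identify
$$\mathcal K(\mathcal H)\rtimes_{\operatorname{Ad}U}N_{\mathbb R}=\mathcal K(\mathcal H^\vee).$$
Every $V_c^\vee$ commutes with $U$; for $c=b$, the two scalar commutators cancel. Also $\operatorname{Ad}V_c^\vee=\operatorname{Ad}V_c$ on $\mathcal K(\mathcal H)$. Averaging gives $\mathcal K(\mathcal H^\vee)^s=\mathcal K(\mathcal H)^s\rtimes N_{\mathbb R}$, and then (4.1) gives
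$$\mathcal A(\mathcal H^\vee)=\mathcal A(\mathcal H)\rtimes N_{\mathbb R}.$$
Let $\Phi$ be the Connes–Thom isomorphism, for a fixed orientation of $N_{\mathbb R}$. By naturality it is independent of $\mathcal H$ and commutes with the $\lambda_c$.

The action $\operatorname{Ad}U^\vee$ is the dual action. An element of $\mathcal H^{\vee\vee}_u$ is a function $\zeta(\mu,y)\in\mathcal H_y$, quasi-periodic in both variables. By Fourier series,
$$(J\zeta)(y)=U(y)\int_{T_M}e(-\langle\mu,u\rangle)\,\zeta(\mu,y+u)\,d\mu$$
defines a unitary $\mathcal H^{\vee\vee}_u\to \mathcal H_u\otimes L^2(N_{\mathbb R})$, independent of the lift of $u$ to $N_{\mathbb R}$.

Under $J$, an element $k\in\mathcal K(\mathcal H)$ acts at $y$ by $U(y)kU(y)^{-1}$, the group $N_{\mathbb R}$ acts by translation in $y$, and $\mu\in M_{\mathbb R}$ acts by $e(-\langle\mu,y\rangle)$. So $J$ implements Takai duality. Substitution also shows that $JV_c^{\vee\vee}J^{-1}=V_c\otimes1$. Hence the Takai isomorphism induces the identification of Lemma 4, and the last assertion follows. ∎

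We will also use a partial version. Suppose $N=N_1\oplus N_2$, and each $n_a$ and each $m_b$ lies in a single summand of $N$ or $M$. Apply the same formulas with $y\in N_{1,\mathbb R}$ only, leaving the $V_c$ of the second summand unchanged. This gives an isomorphism $\Phi_1$ that dualizes the first summand, and likewise there is $\Phi_2$. The same proof, and iteration of crossed products, give
$$\Phi_2\Phi_2=\pm1,\qquad\Phi=\pm\Phi_2\Phi_1. \tag{4.2}$$

### 4.3. Comparison with the finite model

Let $\mathfrak d_A$ be the datum obtained by forgetting $B$, and define $Z$ as in §3. A module $\mathcal H_0$ for $\mathfrak d_A$ pulls back to $Q\times\mathbb T^A\times T_N$. By means of the $V_a$, it descends to a $G$-equivariant field on $Z$. The algebra of invariant compact operators on this field is $\mathcal A(\mathcal H_0)$.

For the standard module this algebra is $C(Z,\mathcal K(L^2G))^G$. So the Green–Julg theorem gives
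$$K(\mathfrak d_A)=K^*_G(Z),$$
by sending a projection to its range. This identification respects tensor products and conjugation. Under it, $\lambda_a$ is multiplication by the $a$-th character of $G$, which is the line bundle $L_a$.

Call an open set $O\subset Q\times T_N$ *saturated* if, over each $Q_a$, it is invariant under translation by $\mathbb Rn_a$. It defines an ideal $\mathcal A(\mathcal H_0)|_O$. The K-theory $K(\mathfrak d_A|O)$ of this ideal is the compactly supported $G$-equivariant K-theory of the corresponding open subset of $Z$.

Let $I=(I_b)$ be a family of nonempty open intervals of length at most $1$, and put
$$O_I=\{(q,u):\ \langle m_b,u\rangle\in I_b+\mathbb Z\text{ whenever }q\in Q_b\}.$$
Over $Q_b$, let $r_b\in I_b$ denote the representative of $\langle m_b,u\rangle$.

Let $O\subset O_I$ be saturated and let $\mathcal H$ be a module for $\mathfrak d$. A *frame* on $O$ is a $*$-strongly continuous family of isometries $\iota(q,u):\mathcal H_{0,u}\to\mathcal H_u$ such that

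* $\iota$ intertwines the $V_a$ over $Q_a$, and
* $V_b(s)\iota=e(sr_b)\iota$ over $Q_b$.

The homomorphism $k\mapsto\iota k\iota^*$ induces a map $j_I:K(\mathfrak d_A|O)\to K(\mathfrak d)$. This map does not depend on the frame, because $(\cos\theta)\iota_1\oplus(\sin\theta)\iota_2$ is a path of frames into $\mathcal H_1\oplus\mathcal H_2$. Taking direct sums shows that it does not depend on $\mathcal H_0$ either.

Frames exist on $O_I$. Choose a continuous $h_b\ge0$ on $\mathbb T$ that is positive exactly on the image of $I_b$. Let $\xi_b(q,u)\in L^2[0,1]$ be the normalization of the function
$$t\longmapsto(1-q_b)\,t+q_b\,h_b(\langle m_b,u\rangle)\,e(r_bt),$$
where the second term is zero when $h_b=0$. This function is nonzero for $(q,u)\in O_I$. Then $\iota=1\otimes\bigotimes_b\xi_b$ is a frame into $\mathcal H_0\otimes L^2([0,1]^B)$. It intertwines $V_a$ because, over $Q_a$, each $b$ has $q_b=0$ or $\langle m_b,n_a\rangle=0$. We call it the *standard frame*.

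**Lemma 6.** *The map $j_I:K(\mathfrak d_A|O_I)\to K(\mathfrak d)$ is an isomorphism. It commutes with the $\lambda_a$, and $j_I=\lambda_b\,j_{I-e_b}$, where $I-e_b$ has $I_b$ shifted by $-1$.*

*Proof.* The standard frame commutes with $\Lambda_a$, and $\Lambda_b$ turns a frame for $I-e_b$ into a frame for $I$. This gives the last two claims.

For the first, use standard modules and filter by the skeleta of $Q$. By the five lemma it suffices to work over one open cell. There $s(q)$ is constant; let $\sigma$ and $\tau$ be its intersections with $A$ and $B$. Over this cell we may use the frame $\prod_{b\in\tau}e(r_bt_b)$, which is independent of $q$. Put
$$\tilde T=\{(u,r)\in T_N\times\mathbb R^\tau:\ r_b\equiv\langle m_b,u\rangle \bmod 1\}.$$

For fixed $u$, the functions $e(r\cdot t)$ with $(u,r)\in\tilde T$ form an orthonormal basis of $L^2([0,1]^\tau)$. They are eigenvectors of the $V_b$, $b\in\tau$, with distinct weights. So the subalgebra of $\mathcal K(\mathcal H)$ fixed by these circles is
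$$C_0(\tilde T)\otimes\mathcal K(L^2\mathbb T^A)\otimes\mathcal K(L^2[0,1]^{B\setminus\tau}).$$
Before we take $\mathbb T^\sigma$-invariants, our homomorphism is extension by zero from $\{r\in\prod I_b\}\subset\tilde T$, tensored with a rank one projection in the last factor.

The $m_b$, $b\in\tau$, are independent and vanish on the $n_a$, $a\in\sigma$. Hence $\tilde T\cong\{r=0\}\times\mathbb R^\tau$ equivariantly, with $\mathbb T^\sigma$ acting trivially on $\mathbb R^\tau$. The inclusion $C_0(\prod I_b)\subset C_0(\mathbb R^\tau)$ is a homotopy equivalence, and the lemma follows. ∎

### 4.4. Proof of Theorem B and Corollary 2

The open set $Z\setminus F$ corresponds to $O_I$ with $I_b=(\frac13-\phi_b,\frac23-\phi_b)$. Lemmas 2, 3 and 6 give
$$K^*(X,W)\cong K_G^*(Z,F)\xrightarrow{\ j_I\ }K(\mathfrak d). \tag{4.3}$$
This isomorphism takes $\otimes L_a$ to $\lambda_a$.

Let the phases move along a path. The three lemmas hold, with the same proofs, for the total spaces over $[0,1]$, with $C([0,1],\mathcal A(\mathcal H))$ in place of $\mathcal A(\mathcal H)$. So the groups $K^*(X,W)$ form a local system, and (4.3) trivializes its pullback to $\phi\in\mathbb R^B$. Increasing $\phi_b$ by $1$ replaces $I$ by $I-e_b$. Therefore
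$$\mathrm{mon}_b=j_{I-e_b}^{-1}\,j_I=j_I^{-1}\lambda_b\,j_I .$$

In the same way $K^*(X',W')\cong K(\mathfrak d^\vee)$, with $\otimes L_b'$ corresponding to $\lambda_b$ and $\mathrm{mon}'_a$ to $\lambda_a$. Proposition 5 now proves Theorem B. ∎

For Corollary 2, take $N\supset\mathbb Z^d$ with $N/\mathbb Z^d=\Gamma$. Let the $n_a$ be the standard basis and the $m_b$ the exponent vectors of $f$. Let each fan consist of one simplicial cone and its faces, and take $\nu=0$. The two models are $([\mathbb C^d/\Gamma],f)$ and $([\mathbb C^d/\Gamma^T],f^T)$. By weighted homogeneity, $f$ is an equivariant fibre bundle over $\mathbb C^*$, so $\{\operatorname{Re}f\ge1\}\simeq f^{-1}(1)$. The same holds for $f^T$. ∎

## 5. Complete intersections

Return to §1.2. Put $N=N_0\oplus\mathbb Z^r$ and $M=M_0\oplus\mathbb Z^r$, so that $d=n+2r$. Let the $n_a$ and $m_b$ be the elements of $A$ and $B$.

We use the following properties of nef-partitions, and their mirror versions [BB1].

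* Each nonzero lattice point of $\nabla$ lies in exactly one $\nabla_i$.
* Each nonzero vertex of $\Delta_j$ is a vertex of $\Delta$.
* The convex function $h_j=-\min_{m\in\Delta_j}\langle m,\cdot\rangle$ is linear on the cone over each face of $\nabla$. It equals $\delta_{ij}$ at the nonzero lattice points of $\nabla_i$.

Let $E=\bigoplus\mathcal O(E_j)$, and let $\pi:X\to P$ be the total space of $E^\vee$. Its fan $\Sigma$ has ray generators $A$ and convex support $\{(y,s):s_j\ge h_j(y)\}$. All generators lie on the hyperplane $\sum s_j=1$, and a strictly convex support function pulls back from $P$. So $\Sigma$ is convex, and likewise so is $\Sigma'$. Finally,
$$\langle(m,e_j),(v,e_i)\rangle=\langle m,v\rangle+\delta_{ij}\ge0.$$
We thus have a convex Clarke pair. Its potential is $W=\langle p,f\rangle$, where $p\in E^\vee$ and $f=(f_1,\dots,f_r)$. Its line bundles $L_a$ are the pullbacks of those in §1.2.

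The monomials of $f_j$ include the vertices of $\Delta_j$, so they generate $\mathcal O(E_j)$. Hence $\|w\|$ is bounded above and below by positive multiples of $|p|$.

By (2.1) and homogeneity in $p$, the derivative of $W$ along the torus orbit is nonzero wherever $p\ne0$. Over a point of $Y$, this says that the $df_j$ are independent on the toric stratum through that point. So $Y$ is smooth and transverse to all strata, for all phases.

The set $\{\operatorname{Re}W\ge1\}$ is a bundle of half-spaces over $P\setminus Y$. The Thom isomorphism therefore gives
$$K^i(Y)\cong K^i(P,P\setminus Y)\cong K^i(X,W). \tag{5.1}$$
This commutes with $\otimes L_a$. It is defined in families, so it also commutes with monodromy. Since $d\equiv n\pmod 2$, Theorem B gives the isomorphism $\Phi$ and part (1) of Theorem A.

## 6. The Euler form

In this section $\pm$ denotes a sign that may depend on the data and on degrees, but not on the classes. Let $\alpha,\beta\in K^i(Y)$. We use the same letters for their images in $K(\mathfrak d)$.

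We first express $\chi(\alpha,\beta)$ as an index on $X$. We then identify this index with a trace that is invariant under T-duality.

### 6.1. From $Y$ to $X$

Increasing every phase by $\frac12$ fixes $Y$, replaces $W$ by $-W$, and replaces $I$ by $I-\frac12$. Use superscripts $\pm$ for the sets attached to $\pm W$. By §4.4, the Thom classes of $\alpha$ for $W$ and of $\beta$ for $-W$ correspond to classes
$$\alpha_0\in K_G(Z,F^+),\quad\beta_0\in K_G(Z,F^-),\qquad j_I\alpha_0=\alpha,\quad j_{I-1/2}\beta_0=\beta .$$
Put $Q_B=\bigcup_bQ_b$. The union $F^+\cup F^-$ is the whole preimage of $Q_B$. So $\bar\alpha_0\beta_0$ has compact support over $Q\setminus Q_B$, and its pullback under $g$ has compact support in $X$.

**Lemma 7.** $\chi(\alpha,\beta)=\pm\operatorname{ind}_X g^*(\bar\alpha_0\beta_0)$.

*Proof.* By Lemma 2, the two Thom classes lift uniquely to $K(X,\mathcal U^\pm)$. Conjugate the first and multiply. The sets $\Omega^+\cup\Omega^-$ and $H_\eta^+\cup H_\eta^-$, for $\eta>0$, have relatively compact complements. So the product, as a compactly supported class, can be computed with either pair of sets. With $\Omega^\pm$ it is $g^*(\bar\alpha_0\beta_0)$. We now compute it with $H_\eta^\pm$.

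Use a Hermitian metric to identify $E^\vee=\bar E$. Choose $0<\gamma<\frac12$ so that $\{|f|\le\gamma\}$ lies in a tubular neighbourhood of $Y$. Extend $\alpha$ and $\beta$ to that neighbourhood. Consider the sections
$$s_\pm=f\pm\frac{\gamma\bar p}{1+|p|}$$
of $\pi^*E$. On the zero set of $s_\pm$ we have
$$\pm W=-\frac{\gamma|p|^2}{1+|p|}\le\gamma(1-|p|).$$
For small $\eta>0$ we have $\eta\rho\le\gamma(1+|p|)$, so this zero set misses $H^\pm_\eta$.

Thus $\alpha\cdot s_+^*\mathrm{Th}_E$ and $\beta\cdot s_-^*\mathrm{Th}_E$ lie in $K(X,H_\eta^+)$ and $K(X,H_\eta^-)$. Letting $\gamma$ decrease to $0$ shows that, relative to $H_0^\pm$, they are the classes (5.1).

The section $(\bar s_+,s_-)$ of $\pi^*(E^\vee\oplus E)$ vanishes exactly on $Y=\{f=p=0\}$. Its normal derivative is the case $t=1$ of the family of isomorphisms
$$(f,p)\mapsto(t\bar f+\gamma p,\ f-t\gamma\bar p),\qquad 0\le t\le 1,$$
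which is complex linear at $t=0$. So the product is the pushforward of $\bar\alpha\beta$ along $Y\subset X$. Its index is $\chi(\alpha,\beta)$. ∎

### 6.2. The index after T-duality

Consider a datum whose set $A$ is empty, and take all intervals equal to $(-1,0)$. Lemma 6 identifies its K-group with the compactly supported K-theory of the space $O_{(-1,0)}$. Restricting to the identity of the torus defines a map
$$\operatorname{res}:K(\text{datum})\to K_c^*\Big(Q\setminus\bigcup_cQ_c\Big),$$
where $c$ runs over the indices of the datum.

This applies to $\mathfrak d_A^\vee$. Over $Q\setminus Q_B$, where Lemma 6 holds by the same proof, it takes values in $K_c^*(Q^\circ)$.

The set $q^{-1}Q^\circ=\{\|w\|<\delta/2\}\cap N_{\mathbb R}$ is nonempty, open and convex in $N_{\mathbb R}$, and it is relatively compact in $X_+$. So Lemma 3(b) gives an isomorphism
$$\textstyle\int:K_c^d(Q^\circ)\cong K^d_c(N_{\mathbb R})\cong\mathbb Z .$$

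**Lemma 8.** *If $\kappa\in K^0_G(Z)$ is given with compact support over $Q\setminus Q_B$, then $\operatorname{ind}_Xg^*\kappa=\pm\int\operatorname{res}\Phi\kappa$, where $\Phi$ is the duality for $\mathfrak d_A$.*

*Proof.* Embed $X$ in the projective toric orbifold $\bar X=\mathbb P(E^\vee\oplus\mathcal O)$. The simple polytope $\bar X_+$, with its facets and their ray generators $n_a$, carries a datum with $B=\emptyset$. The space $Z$ of this datum is the usual presentation of $\bar X$ by angle coordinates, so its K-group is $K^*(\bar X)$.

The maps $\Phi$, $j$ and $\operatorname{res}$ commute with pullback along $q$ and with extension by zero. It therefore suffices to prove
$$\textstyle\int\operatorname{res}\Phi\kappa=\pm\operatorname{ind}_{\bar X}\kappa\qquad\text{for }\kappa\in K^0(\bar X).$$

The Białynicki-Birula decomposition has pieces $[\mathbb C^k/\Gamma]$ with $\Gamma$ finite abelian. So $K^0(\bar X)$ is spanned by toric line bundles restricted to closed strata. By Koszul resolutions it is spanned by the $\mathcal O(D)$, $D=\sum\ell_aD_a$. An ample line bundle from the coarse space acts unipotently on $K^0(\bar X)$. We may therefore assume that $D$ and $D+\frac12\sum D_a$ are ample.

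In the standard module, $\mathcal O(D)$ is the class of the projection onto $e(\ell\cdot t)$. This projection commutes with $U$. By naturality, $\Phi\mathcal O(D)$ is the image of the Bott class under the resulting homomorphism
$$C_0(\bar X_+\times M_{\mathbb R})=C(\bar X_+)\rtimes N_{\mathbb R}\to\mathcal A(\mathcal H^\vee).$$
Explicitly, a function $h$ multiplies the vector $\zeta_\mu=e(\ell\cdot t)e(\langle\mu,y\rangle)$ by $h(q,\mu)$, and vanishes on the orthogonal complement of these vectors. The vector $\zeta_\mu$ has $V_a^\vee$-weight $\ell_a+\langle\mu,n_a\rangle$.

Let $\mu_0$ be the moment map identifying $\bar X_+$ with the polytope $\{\ell_a+\langle\mu,n_a\rangle\ge-\frac12\}$. Represent the Bott class by the Thom class of a thin tube around the graph of $\mu_0$. Over the $a$-th facet, the weights on this tube are close to $-\frac12$. So the tube embeds in $O_{(-1,0)}\subset\bar X_+\times T_M$, and $\zeta_\mu$ is a frame on it.

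Hence $j^{-1}\Phi\mathcal O(D)$ is the Thom class of the graph of $\mu_0\bmod M$. Restricting to $0\in T_M$ and integrating counts the points where $\mu_0\in M$. All of them count with one sign, independent of $D$, because $\mu_0$ is the gradient of a strictly convex function on $N_{\mathbb R}$. Their number is
$$\#\{m\in M:\ell_a+\langle m,n_a\rangle\ge0\text{ for all }a\}=h^0(\bar X,\mathcal O(D)).$$
By Demazure vanishing this is $\operatorname{ind}_{\bar X}\mathcal O(D)$. ∎

### 6.3. A self-dual trace

The *double* $\mathfrak e$ of $\mathfrak d$ is the datum with lattice $N\oplus N$ and vectors $(n_a,n_a)$ and $(-m_b,m_b)$. If $\mathcal H$ is a module for $\mathfrak d$, then $\bar{\mathcal H}\boxtimes\mathcal H$ is a module for $\mathfrak e$, with operators $\bar U\boxtimes U$, $\bar V_c\otimes V_c$ and $1\otimes\Lambda_c$. Pointwise tensor product over $Q$ defines a class $\bar\alpha\times\beta\in K(\mathfrak e)$.

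Changing the sign of the first coordinate identifies $\mathfrak e^\vee$ with the double of $\mathfrak d^\vee$. It also identifies $(\bar{\mathcal H}\boxtimes\mathcal H)^\vee$ with $\overline{\mathcal H^\vee}\boxtimes\mathcal H^\vee$. Since the Connes–Thom map commutes with products and conjugation,
$$\Phi(\bar\alpha\times\beta)=\pm\,\overline{\Phi\alpha}\times\Phi\beta. \tag{6.1}$$

Write $N\oplus N=N_1\oplus N_2$, with $N_1$ the diagonal and $N_2$ any complement. The vectors indexed by $A$ lie in $N_1$, and those indexed by $B$ lie in $M_2=N_1^\perp$. Dualizing the first summand gives a datum on $M_1\oplus N_2$ in which every index of $C$ has type $B$. We can therefore define
$$\operatorname{tr}=\operatorname{res}\circ\,\Phi_1:K(\mathfrak e)\to K_c^*(Q^\circ).$$

In the double of $\mathfrak d^\vee$, the diagonal is $M_2$ and $M_1$ is a complement. Its trace is thus $\operatorname{tr}'=\operatorname{res}\circ\,\Phi_2$, with the same map $\operatorname{res}$. By (4.2),
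$$\operatorname{tr}'\Phi=\pm\operatorname{res}\Phi_2\Phi_2\Phi_1=\pm\operatorname{tr}. \tag{6.2}$$

**Lemma 9.** *For any complement $N_2$, we have $\operatorname{tr}(\bar\alpha\times\beta)=\pm\operatorname{res}\Phi(\bar\alpha_0\beta_0)$.*

*Proof.* Take frames $\iota$ for $I$ and $\iota'$ for $I-\frac12$. Over $Q_b$, the tensor product $\bar\iota\otimes\iota'$ has $V_b$-weight in $(I_b-\frac12)-I_b\subset(-1,0)$. So it is a frame for $\mathfrak e$ with intervals $(-1,0)$, defined on a saturated subset of
$$O=\{(q,u_1,u_2)\in Q\times T_{N_1}\times T_{N_2}:\ \langle(-m_b,m_b),u_2\rangle\notin\mathbb Z\text{ if }q\in Q_b\}.$$
Write $j^B$ for the map $j$ of $\mathfrak e$ with these intervals. Then $\bar\alpha\times\beta=j^B(\omega)$, where $\omega\in K(\mathfrak e_A|O)$ is the extension by zero of $\bar\alpha_0\times\beta_0$. The locus $u_2=0$ in $O$ is the diagonal torus over $Q\setminus Q_B$, and $\omega$ restricts there to $\bar\alpha_0\beta_0$.

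Now compute $j^B$ with the standard frame $1\otimes\xi$. The vector $\xi$ depends only on $(q,u_2)$. So tensoring with the projection onto $\xi$ is $N_{1,\mathbb R}$-equivariant, and it commutes with $\Phi_1$.

After dualizing the first summand, let $j^A$ be the map $j$ for the indices in $A$, with intervals $(-1,0)$, taken over the open set of $(q,u_2)$ that defines $O$. It is an isomorphism by the cell-by-cell proof of Lemma 6, with $u_2$ as a parameter. A frame for $j^A$ tensored with $\xi$ is a frame for the map $j$ of all of $C$. Hence
$$j^{-1}\Phi_1j^B\omega=(j^A)^{-1}\Phi_1\omega .$$

Restrict both sides to the identity of $T_{M_1}\times T_{N_2}$. The left side gives $\operatorname{tr}(\bar\alpha\times\beta)$. Restriction to $u_2=0$ commutes with $\Phi_1$ and $j^A$, so the right side gives $\pm\operatorname{res}\Phi(\bar\alpha_0\beta_0)$. ∎

### 6.4. End of the proofs

Lemmas 7, 8 and 9 give
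$$\textstyle\chi(\alpha,\beta)=\pm\int\operatorname{tr}(\bar\alpha\times\beta).$$
Applied to the mirror, they give
$$\textstyle\chi(\Phi\alpha,\Phi\beta)=\pm\int'\operatorname{tr}'(\overline{\Phi\alpha}\times\Phi\beta).$$
Both $\int$ and $\int'$ are isomorphisms $K_c^d(Q^\circ)\to\mathbb Z$, so they agree up to sign. Equations (6.1) and (6.2) now prove part (2) of Theorem A. ∎

It remains to prove Corollary 1. Its first statement is Theorem A with $n=3$. For the rest, recall that the Atiyah–Hirzebruch spectral sequence of a closed oriented 6-manifold degenerates [Tr, §2]. When $Y$ is connected with $b_1=0$, this gives an exact sequence
$$0\to H^5(Y,\mathbb Z)\to K^1(Y)\to H^3(Y,\mathbb Z)\to0,$$
in which $H^5(Y,\mathbb Z)\cong H_1(Y,\mathbb Z)$ is finite. So $K^1/\mathrm{tors}=H^3/\mathrm{tors}$, and by the index theorem $\chi$ is the cup product pairing up to sign. Applying this to $Y'$ gives the isomorphism of lattices.

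The sequence also gives $|\operatorname{Tors}K^1(Y)|=|H_1(Y,\mathbb Z)|\cdot|\operatorname{Tors}H^3(Y,\mathbb Z)|$. Poincaré duality and universal coefficients give $\operatorname{Tors}K^1(Y)\cong\operatorname{Tors}K^0(Y)$. By Theorem A, the latter is $\operatorname{Tors}K^1(Y')$. ∎
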